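\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\td}{\mathbf{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SDiff}{\mathrm{SDiff}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\conv}{\overline{\mathrm{conv}}}
\newcommand{\vol}{\mathrm{Vol}}

\newtheorem{Theorem}{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
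\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\title{Haar measures for tame Lie groups and unitary representations of their central extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
We construct a quasi-invariant `Haar measure' on a completion of every nuclear tame Fr\'echet--Lie group, and prove the Gelfand--Raikov theorem for these groups. In particular, each of their central extensions by $\U(1)$ comes from an irreducible smooth projective unitary representation. We then show that the centrally extended loop group $L\SDiff(\bS^2)$ has unitary representations at every integral central charge, but no nontrivial ones of positive energy.
\end{abstract}

\section{Introduction}

The symmetries of a quantum system act on rays, so the group that acts on its Hilbert space is a central extension by $\U(1)$. For many infinite dimensional Lie groups these extensions have been classified by cohomological means. Such a classification lists the central charges that \emph{might} occur in a quantum system. It does not tell us which of them \emph{do}.

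For a locally compact group this is no issue. Haar measure yields the regular representation, and by the Gelfand--Raikov theorem the irreducible unitary representations separate points. An infinite dimensional Lie group carries no Haar measure, and representations of its central extensions have had to be found case by case, most often from highest weight modules.

The loop group $L\SDiff(\bS^2)$ of area-preserving diffeomorphisms of the sphere is a good example. Janssens and Wang \cite{JW26} classified its central extensions, and proposed it as a symmetry group for quantum field theories in $2+1$ dimensions. Their programme needs a projective unitary representation with nonzero central charge. They leave its existence open, and ask whether it can be obtained from highest weight representations of $L\mathfrak{su}(k+1)$ as $k\to\infty$.

In this paper we solve the existence problem, for this group and for every Lie group that is \emph{tame} in the sense of Hamilton \cite{Ham82} and modelled on a nuclear power series space. We call these groups \emph{nuclear tame} (Definition~\ref{def:tame}). They include the groups of all, of volume-preserving, and of Hamiltonian diffeomorphisms of a closed manifold, and the groups of smooth maps from a closed manifold into any finite dimensional Lie group.

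\subsection{Main results and structure of the paper}

A unitary representation is called \emph{smooth} if the vectors with smooth orbit map are dense. The first result is that nuclear tame Lie groups have an ample supply of them.

\begin{TheoremA}
Let $G$ be a nuclear tame Lie group.
\begin{itemize}
\item[a)] There is a continuous left invariant metric on $G$ whose completion $\overline G$ carries a probability measure $\mu$ that is quasi-invariant under $G$. The regular representation on $L^2(\overline G,\mu)$ is smooth and faithful.
\item[b)] There is a smooth unitary representation of $G$ on a separable Hilbert space which is a homeomorphism onto its image for the strong operator topology.
\item[c)] The irreducible smooth unitary representations separate the points of $G$.
\end{itemize}
\end{TheoremA}

By \cite[Thm.~4.3, Cor.~4.5]{JN19}, a smooth projective unitary representation of a connected Lie group lifts to a smooth unitary representation of a central Lie group extension by $\U(1)$. The second result is the converse.

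\begin{TheoremB}
Let $\U(1)\to G^{\sharp}\to G$ be a central Lie group extension of a nuclear tame Lie group. Then $G^{\sharp}$ has an irreducible smooth unitary representation in which every $z\in\U(1)$ acts as $z\one$.
\end{TheoremB}

So integrability is the only obstruction to realising a Lie algebra cocycle on a Hilbert space. This applies, for instance, to all integrable Lichnerowicz cocycles for exact volume-preserving diffeomorphisms \cite{Is96}, and to the extensions of groups of Hamiltonian diffeomorphisms in \cite{DJNV21}.

Quasi-invariant measures on completions were known for particular groups. The closest precedent is Shavgulidze's measure on diffeomorphisms of finite regularity \cite{Sh78,Sh97}, which Shimomura used to obtain smooth vectors and irreducible decompositions for diffeomorphism groups \cite{Shi01,Shi05}. See also \cite{MM90} for loop groups, and \cite{Lu01,Ko18} for further constructions and the general programme. These measures are built from explicit formulas for the group at hand. Ours uses nothing but a tame estimate for the group law. That is why it applies to central extensions, which need not act faithfully on any finite dimensional manifold. We do not know of an earlier version of Theorem~A or~B in this generality.

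Now let $\cL$ be the simply connected cover of $L\SDiff(\bS^2)_0$. Its Lie algebra is $L\fk=C^\infty(\bS^1,\fk)$, where $\bS^1=\R/2\pi\Z$ and $\fk=C_0^\infty(\bS^2)$ is the Poisson algebra of functions with mean zero for the round area form $\omega$. By \cite[Thm.~A]{JW26}, each class in the continuous cohomology $H^2(L\fk,\R)$ contains exactly one multiple $c\psi_\infty$ of
\[
\psi_\infty(F_1,F_2)=\frac{12\pi}{\vol(\bS^2)^3}\int_{\bS^1}\Big(\int_{\bS^2}F_1\,\partial_tF_2\;\omega\Big)dt,
\]
and it integrates to a central $\U(1)$-extension of $\cL$ precisely for $c\in\Z$. We say that a smooth projective unitary representation has \emph{central charge} $c$ if its derived representation can be normalised so that
\begin{equation}\label{eq:charge}
[d\rho(F_1),d\rho(F_2)]=d\rho(\{F_1,F_2\})+ic\,\psi_\infty(F_1,F_2)\one .
\end{equation}
The groups $\R$ and $\SO(2)$ act on $\cL$ by rotating the loops.

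\begin{TheoremC}
Smooth projective unitary representations of $\cL$ with central charge $c$ exist if and only if $c\in\Z$.
\begin{itemize}
\item[a)] For every $c\in\Z$, the group $\cL\rtimes\SO(2)$ has an irreducible smooth projective unitary representation of central charge $c$, with a smooth ray that is fixed by $\SU(2)\times\SO(2)$.
\item[b)] If the generator of $\R$ is semibounded in a smooth projective unitary representation of $\cL\rtimes\R$, then $c=0$ and $\cL$ acts trivially.
\end{itemize}
The same holds for the loop group twisted by the antipodal map.
\end{TheoremC}

Section~\ref{sec:tame} contains definitions and examples. The heart of the paper is Section~\ref{sec:measure}, where we construct the measure. Theorems~A and~B are proved in Section~\ref{sec:regular}, and Theorem~C in Section~\ref{sec:loop}.

\subsection{Consequences for QFTs in 2+1 dimensions}

Theorem~C a) supplies the objects sought in \cite[\S1.2]{JW26}: a state on the enveloping algebra of the centrally extended Lie algebra, a representation at the group level, and a net of von Neumann algebras on $\bS^1\times\bS^2$ that is local and $\SO(2)\times\SO(3)$-covariant (Remark~\ref{rk:net}).

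Part b) shows that a nontrivial representation of this kind can never satisfy the spectrum condition. We prove more: for $c\neq0$ the enveloping algebra has no ground states and no KMS states, whether integrable or not (Theorem~\ref{thm:nogo}). In particular, the fuzzy sphere limit of highest weight states does not exist at nonzero central charge (Remark~\ref{rk:fuzzy}).

\section{Nuclear tame Lie groups}\label{sec:tame}

As in \cite{Ham82,JN19}, a map is $C^m$ if its iterated directional derivatives up to order $m$ exist and are jointly continuous. A vector in a unitary representation is $C^m$ if its orbit map is.

Let $(\lambda_i)$ be a countable family with $\lambda_i\ge1$ and $\sum_i\lambda_i^{-d}<\infty$ for some $d$. The associated \emph{nuclear power series space} is
\[
E=\Big\{x=(x^i)\,;\ x^i\in\R,\ \|x\|_k^2:=\sum_i\lambda_i^{2k}|x^i|^2<\infty\text{ for all }k\in\N\Big\}.
\]
We write $B_k(\delta)=\{x\in E\,;\,\|x\|_k<\delta\}$. Let $\Pi_N$ be the projection onto the space $E_N$ spanned by the coordinates with $\lambda_i\le N$. Then $\dim E_N\le CN^d$, and for $k\le l$ we have
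\begin{gather}
\|\Pi_Nx\|_l\le N^{l-k}\|x\|_k,\qquad \|x-\Pi_Nx\|_k\le N^{k-l}\|x\|_l,\label{eq:smoothing}\\
\|x\|_k\le\|x\|_0^{1-k/l}\,\|x\|_l^{k/l}.\label{eq:interp}
\end{gather}

\begin{Definition}\label{def:tame}
A Fr\'echet--Lie group $G$ with countably many components is \emph{nuclear tame} if it has a chart with values in a nuclear power series space $E$, sending $\one$ to $0$, in which
\[
\|xy\|_k+\|x^{-1}\|_k\le C_k\big(1+\|x\|_{k+r}+\|y\|_{k+r}\big)\qquad(k\in\N)
\]
for a fixed $r$, and for all $x,y$ in a fixed identity neighbourhood.
\end{Definition}

Such a group is separable and metrisable. We identify the domain of the chart with its image, so that $xy$ is a product in $G$ and $x+y$ a sum in $E$.

\subsection{Examples}

Let $M$ be a closed manifold. By Weyl's law, a space of smooth sections over $M$ that is the closed span of eigenvectors of a Laplacian $\Delta$ is a nuclear power series space. The $\lambda_i$ are the eigenvalues of $(1+\Delta)^{1/2}$, and the Sobolev norms $\|\cdot\|_k$ are equivalent to the $C^k$-norms up to a fixed shift of $k$.

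Composition with a fixed smooth map is tame, and so are composition and inversion in $\Diff(M)$ \cite[\S\S II.2.2--2.3]{Ham82}. Hence $\Diff(M)$ is nuclear tame, and so is the group of smooth maps from $M$ to a finite dimensional Lie group. For volume-preserving diffeomorphisms one uses \cite[Thm.~III.2.5.3]{Ham82}, and for symplectomorphisms the Weinstein chart, as in Lemma~\ref{lem:looptame} below. The exact volume-preserving and the Hamiltonian subgroups are locally graphs over the exact vector fields, with values in a finite dimensional space. So they are nuclear tame as well.

\begin{Lemma}\label{lem:ext}
A central Lie group extension $G^\sharp$ of a nuclear tame Lie group by $\U(1)$ is nuclear tame.
\end{Lemma}
\begin{proof}
A smooth local section gives a chart in $E\oplus\R$, where the new coordinate has weight $\lambda=1$. The $E$-components of the product and the inverse are those of $G$. Their $\R$-components are continuous, hence bounded near the identity.
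\end{proof}

\subsection{Local estimates}

From now on $G$ is nuclear tame. On $E^p$ we use the maximum of the norms of the components.

\begin{Lemma}\label{lem:local}
Let $f$ be a $C^m$ map from a neighbourhood of $0\in E^p$ to a Fr\'echet space with a continuous seminorm $|\cdot|$. Then there are $b,R,C$ such that
\[
|D^jf(x)(u_1,\ldots,u_j)|\le C\|u_1\|_b\cdots\|u_j\|_b\quad\text{for }\|x\|_b<R,\ 1\le j\le m.
\]
\end{Lemma}
\begin{proof}
The left hand side is jointly continuous and vanishes at the origin, so it is bounded when $x,u_1,\ldots,u_j$ lie in a suitable ball. Now rescale the $u_i$.
\end{proof}

We call $(b,R)$ \emph{admissible} for $(k,m)$ if $b\ge k$, $R\le1$, and both of the maps $\Theta(x,y,z)=xyz$ and $\Theta(x,y,z)=x^{-1}yz$ send $B_b(R)^3$ into the chart and satisfy
\begin{align}
\|\Theta(x,y,z)\|_l&\le C_l\big(1+\|x\|_{l+r}+\|y\|_{l+r}+\|z\|_{l+r}\big)&&(l\in\N),\label{eq:tame}\\
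\|D^j\Theta(u_1,\ldots,u_j)\|_k&\le C\|u_1\|_b\cdots\|u_j\|_b&&(1\le j\le m)\label{eq:der}
\end{align}
on $B_b(R)^3$. After replacing $r$ by $3r$, admissible pairs exist by Lemma~\ref{lem:local}. They stay admissible if $b$ is increased or $R$ is decreased. Since balls are convex, $\Theta$ is then Lipschitz from $\|\cdot\|_b$ to $\|\cdot\|_k$.

For a map $f$ from $B_K(T)$ to a Banach space $Y$, we measure $D^jf$ in the operator norm for $\|\cdot\|_K$. The $C^m$ maps for which $\|f\|_{C^m}:=\sum_{j\le m}\frac1{j!}\sup\|D^jf\|$ is finite form a Banach space $C^m_{\mathrm b}(B_K(T),Y)$. Taylor's formula on lines and polarisation give the Landau--Kolmogorov inequality: for $j<m$ and $0<t\le T$,
\begin{equation}\label{eq:LK}
\sup_{B_K(T)}\|D^jf\|\le C_m\Big(t^{-j}\sup_{B_K(2T)}\|f\|+t^{m-j}\sup_{B_K(2T)}\|D^mf\|\Big).
\end{equation}

\section{Differentiable measures on orbit closures}\label{sec:measure}

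Let $G$ act by isometries on a complete separable metric space $X$. We say that $o\in X$ has \emph{order $k$} if the chart contains a ball $B_k(\delta)$, and $\dist(go,o)\to0$ for $\|g\|_k\to0$. It then has order $k'$ for all $k'\ge k$. Let $\cM(X)$ be the Banach space of finite signed Borel measures with the total variation norm.

\begin{Theorem}\label{thm:measure}
Let $o\in X$ have order $k$, and let $m\ge1$. There exists $K\in\N$ with the following property. For all sufficiently small $\delta>0$, there is a probability measure $\nu$ on the closure of $B_k(\delta)o$ such that
\[
G\to\cM(X),\qquad g\mapsto g_*\nu
\]
is $C^m$, and $\|g_*\nu-\nu\|\to0$ for $\|g\|_K\to0$.
\end{Theorem}

Roughly, $\nu$ is the law of $\xi_0\xi_1\xi_2\cdots o$, where the $\xi_n$ are independent, of rapidly decreasing size, and of rapidly increasing frequency. A left translation by $g$ is mostly absorbed by shifting $\xi_0$. The error is mostly absorbed by shifting $\xi_1$, and so on. As in the Nash--Moser iteration \cite{Mo61,Ham82}, the errors are quadratic, so the $n$-th shift is much smaller than the noise $\xi_n$ in which it has to hide. Since it depends only on $\xi_0,\ldots,\xi_{n-1}$, the change of measure is an explicit product, as in the theorems of Kakutani and Girsanov.

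\subsection{A random Nash--Moser iteration}

After shifting the grading we may assume that $k=0$. Let $(b,R)$ be admissible for $(0,6m)$. For a large integer $s\ge b$ and a large number $N_0$, set
\[
N_{n+1}=N_n^{3/2},\quad L_n=N_n^{5/4},\quad \epsilon_n=N_n^{-s},\quad K=12s+r,\quad 2T=N_0^{-3s/2}.
\]
The letter $\gamma$ stands for exponents that depend only on $b,d,r$ and $m$. Finitely many of them occur in this section, and we choose $s$ so that $s>4(\gamma+1)$ for each. In particular, $K$ does not depend on $\delta$. The constants hidden in $\lesssim$ may depend on $s$, but not on $N_0$, $n$, $g$ or $\xi$. We choose $N_0$ last, large enough to absorb these constants and to ensure that $\sum_nN_n^{-1}<\min(\delta,R/2)$.

Let $Q_n\subset E_{L_n}$ be the cube where all coordinates have modulus at most $2\epsilon_n$, and let $Q=\prod_{n\ge0}Q_n$. For $\xi\in Q$ and $g\in B_K(2T)$, put $x_0=y_0=0$ and
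\begin{equation}\label{eq:rec}
\begin{aligned}
e_n&=y_n^{-1}gx_n,&\qquad x_{n+1}&=\Pi_{N_{n+1}}(x_n\xi_n),\\
h_n&=\Pi_{L_n}e_n,&y_{n+1}&=\Pi_{N_{n+1}}\big(y_n(\xi_n+h_n)\big).
\end{aligned}
\end{equation}
Note that $x_n$ does not depend on $g$, and that $h_n$ depends only on $g,\xi_0,\ldots,\xi_{n-1}$.

\begin{Lemma}\label{lem:iteration}
The recursion \eqref{eq:rec} is defined for all $n$, we have $x_n,y_n\in B_b(R/2)$, and
\[
\|e_n\|_0\le N_n^{-3s/2},\qquad \|x_{n+1}-x_n\|_b\le N_n^{-1},\qquad\|y_{n+1}-y_n\|_b\le N_n^{-1}.
\]
\end{Lemma}
\begin{proof}
The first estimate holds for $e_0=g$. Suppose that it holds for $n$, and that the other two hold for smaller indices. Drop the index from $N_n,L_n,\xi_n,e_n,h_n$. Then $x_n,y_n\in E_N\cap B_b(R/2)$, and by \eqref{eq:smoothing},
\begin{equation}\label{eq:sizes}
\|\xi\|_b\lesssim N^{\gamma-s},\qquad\|h\|_b\le N^{\gamma-3s/2}.
\end{equation}
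In particular $\xi,h\in B_b(R/2)$, so $x':=x_n\xi$ and $y':=y_n(\xi+h)$ lie in the chart. By \eqref{eq:der} we have $\|x'-x_n\|_0\lesssim N^{\gamma-s}$. Since $x_{n+1}-x_n=\Pi_{N_{n+1}}(x'-x_n)$, it follows that $\|x_{n+1}-x_n\|_b\lesssim N^{\gamma-s}$, and likewise for $y$. This gives the second and third estimate.

Let $l=12s$, so that $\|g\|_{l+r}\le1$. By \eqref{eq:tame} and \eqref{eq:smoothing}, we have $\|e\|_l\lesssim N^{l+r}$ and $\|x'\|_l+\|y'\|_l\lesssim L^{l+r}$. As $L/N=N_{n+1}/L=N^{1/4}$, the second part of \eqref{eq:smoothing} yields
\begin{equation}\label{eq:trunc}
\|e-h\|_b+\|x'-x_{n+1}\|_b+\|y'-y_{n+1}\|_b\lesssim N^{\gamma-l/4}=N^{\gamma-3s}.
\end{equation}
So $e,x',y'$ lie in $B_b(R)$ as well. Now
\[
(y')^{-1}gx'=(\xi+h)^{-1}e\,\xi .
\]
Replace $x',y'$ by $x_{n+1},y_{n+1}$ on the left, and $e$ by $h$ on the right. By \eqref{eq:der} and \eqref{eq:trunc}, we find
\[
\|e_{n+1}-\Phi(\xi,h)\|_0\lesssim N^{\gamma-3s},\qquad\text{where }\Phi(\xi,h):=(\xi+h)^{-1}h\,\xi .
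\]
The map $\Phi$ vanishes if $\xi=0$ or $h=0$. Hence $\Phi(\xi,h)=\int_0^1\!\int_0^1\partial_\sigma\partial_\tau\Phi(\sigma\xi,\tau h)\,d\sigma d\tau$, and by \eqref{eq:der} and \eqref{eq:sizes},
\[
\|\Phi(\xi,h)\|_0\lesssim\|\xi\|_b\|h\|_b\lesssim N^{\gamma-5s/2}.
\]
Thus $\|e_{n+1}\|_0\lesssim N^{\gamma-5s/2}$. By the choice of $s$ and $N_0$, this gives $\|e_{n+1}\|_0\le N^{-9s/4}=N_{n+1}^{-3s/2}$.
\end{proof}

\subsection{Dependence on the group element}

For fixed $\xi$, the $y_n$ and $h_n$ are smooth functions of $g$. We write $D^j$ for their derivatives, and indicate the norm on the target by a subscript.

\begin{Lemma}\label{lem:derivatives}
For $0\le j\le m$ we have $\|D^jh_n\|_0\le CN_n^{\gamma-5s/4}$ on $B_K(T)$, where $C$ may depend on $N_0$, but not on $n$ or $\xi$.
\end{Lemma}
\begin{proof}
Let $A_n\ge1$ be the least number such that $\|D^jy_n\|_b\le A_n^j$ on $B_K(2T)$ for $1\le j\le6m$. Then $A_0=1$. The chain rule, \eqref{eq:der} and \eqref{eq:smoothing} give, in turn,
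\[
\|D^je_n\|_0\lesssim A_n^j,\qquad\|D^jh_n\|_b\lesssim L_n^bA_n^j,\qquad\|D^jy_{n+1}\|_b\lesssim N_{n+1}^b(L_n^bA_n)^j.
\]
So $A_{n+1}\le N_n^{3b+1}A_n$. Since $N_0\cdots N_{n-1}\le N_n^2$, we obtain $A_n\le N_n^{6b+2}$, and hence $\|D^{6m}h_n\|_0\lesssim N_n^\gamma$. On the other hand, $\|h_n\|_0\le N_n^{-3s/2}$ by Lemma~\ref{lem:iteration}. Now apply \eqref{eq:LK}, with $6m$ in place of $m$ and $t=TN_n^{-s/(4m)}$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:measure}}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Fix a smooth probability density $\chi$ with compact support in $(-1,1)$, and let $\chi_n(\xi)=\prod_i\epsilon_n^{-1}\chi(\xi^i/\epsilon_n)$ on $E_{L_n}$. A partial derivative of $\chi_n$ of order $j$ affects at most $j$ factors, so its $L^1$-norm is at most $C_j\epsilon_n^{-j}$. The $j$-th derivative of
\[
(E_{L_n},\|\cdot\|_0)\to L^1(E_{L_n}),\qquad h\mapsto\chi_n(\,\cdot+h)
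\]
is therefore bounded by $C_j(\epsilon_n^{-1}\sqrt{\dim E_{L_n}})^j$. By Lemma~\ref{lem:derivatives} and the chain rule, the map $g\mapsto\chi_n(\,\cdot+h_n)-\chi_n$ and its derivatives up to order $m$ are bounded in $L^1$ by $CN_n^{\gamma-s/4}$. This bound is uniform in $g\in B_K(T)$ and $\xi_0,\ldots,\xi_{n-1}$, and it is summable in $n$.

Consider the measures
\[
\bP^n_g=\prod_{j<n}\chi_j(\xi_j+h_j)\,d\xi_j\;\prod_{j\ge n}\chi_j(\xi_j)\,d\xi_j .
\]
Since $\|h_j\|_0\le\epsilon_j$, and since $h_j$ involves only the earlier variables, they are probability measures on $Q$. They depend smoothly on $g$, and $\bP^0$ is constant. Apply the Leibniz rule to $\bP^{n+1}-\bP^n$, and integrate over $\xi_n$ before the earlier variables. This gives
\[
\|\bP^{n+1}-\bP^n\|_{C^m}\le CN_n^{\gamma-s/4}\,\|\bP^n\|_{C^m}.
\]
So $\bP^n$ converges in $C^m_{\mathrm b}(B_K(T),\cM(Q))$ to a family of probability measures $\bP_g$. Under $\bP_g$, the first $n$ variables have the density $\prod_{j<n}\chi_j(\xi_j+h_j)$. By a triangular change of variables, the sequence $\xi':=(\xi_n+h_n)_{n\ge0}$ then has law $\bP^0$.

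By \eqref{eq:der}, we have $\|x_n^{-1}x_{n'}\|_0\le C\|x_{n'}-x_n\|_b$. Since $o$ has order $0$ and $G$ acts by isometries, Lemma~\ref{lem:iteration} shows that $x_n(\xi)o$ converges uniformly on $Q$. The limit $\Xi(\xi)$ is continuous in $\xi$, and lies in the closure of $B_0(\delta)o$. We set
\[
\nu:=\Xi_*\bP^0 .
\]
For $\bP_g$-almost every $\xi$ we have $\xi'\in Q$, and then $y_n=x_n(\xi')$ by \eqref{eq:rec}. Since $\dist(gx_no,y_no)=\dist(e_no,o)$ tends to zero, it follows that $g\,\Xi(\xi)=\Xi(\xi')$. Taking laws under $\bP_g$, we find $g_*\Xi_*\bP_g=\nu$, that is,
\[
(g^{-1})_*\nu=\Xi_*\bP_g .
\]
So $g\mapsto g_*\nu$ is $C^m$ near $\one$, and by left translation on all of $G$. Finally, $\|g_*\nu-\nu\|=\|\nu-(g^{-1})_*\nu\|\le C\|g\|_K$ on $B_K(T)$.
\end{proof}

\section{The regular representation}\label{sec:regular}

We will use Theorem~\ref{thm:measure} three times: on a completion of $G$ to construct a representation, and twice on Hilbert space, to find smooth vectors and irreducible components.

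\subsection{Left invariant metrics of finite order}

Iterating \eqref{eq:tame} suggests that a product of $n$ factors loses $nr$ derivatives. The point of the following proof is that the true loss is independent of $n$.

\begin{Lemma}\label{lem:metric}
For every identity neighbourhood $W$, there is a left invariant metric on $G$ for which $\one$ has finite order, and such that $\dist(\one,g)\ge1$ for $g\notin W$.
\end{Lemma}
\begin{proof}
Let $(b,R)$ be admissible for $(0,1)$, with $B_b(R)\subseteq W$, and let $k=2b+2$. Call a product $B_k(\delta_1)\cdots B_k(\delta_n)$ with $\delta_i\le1$ \emph{small} if it lies in $B_b(R')$ for some $R'<R$. Deleting a factor leaves it small. We claim that it also stays small if a factor $B_k(\epsilon)$ is inserted at any place, provided that $\epsilon$ is small enough.

This is clear for $n=0$. By induction on $n$, we may assume that the enlarged product becomes small when any one factor is deleted. Let $p=g_0\cdots g_n$ be one of its elements. All proper subproducts lie in $B_b(R)$, so $p$ lies in the chart. By \eqref{eq:der}, it depends on each $g_i$ in a Lipschitz fashion from $\|\cdot\|_b$ to $\|\cdot\|_0$. The balls are invariant under $\Pi_N$, so the same applies to $p_N:=(\Pi_Ng_0)\cdots(\Pi_Ng_n)$. From \eqref{eq:smoothing} and $n$ applications of \eqref{eq:tame}, we get
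\[
\|p_{2N}-p_N\|_0\le CN^{b-k},\qquad\|p_N\|_l\le C_lN^{l+nr},
\]
with constants independent of $\epsilon$ and the $g_i$. By \eqref{eq:interp}, $\|p_{2N}-p_N\|_{b+1}$ is bounded by a multiple of a power of $N$, whose exponent tends to $(b-k)+(b+1)=-1$ for $l\to\infty$. Fix $l$ so that it is negative. Since $p_N\to p$, summing over dyadic $N$ gives $\|p\|_{b+1}\le C$.

Let $p^0$ be obtained from $p$ by replacing the inserted factor by $\one$. Then $\|p-p^0\|_0\le C\epsilon$ and $\|p-p^0\|_{b+1}\le2C$. So $\|p-p^0\|_b\le C'\epsilon^{1/(b+1)}$ by \eqref{eq:interp}, which proves the claim.

Put $A_{jj}=B_k(\epsilon_j)$, and $A_{ij}=B_k(\epsilon_i)A_{i+1,j}A_{i+1,j}$ for $i<j$. Then $A_{0,j+1}$ arises from $A_{0j}$ by inserting finitely many factors $B_k(\epsilon_{j+1})$. By the claim, we can choose the radii $\epsilon_0,\epsilon_1,\ldots$ so that all $A_{0j}$ are small. With $A_i=\bigcup_jA_{ij}$, the open symmetric sets $V_i=A_i\cap A_i^{-1}$ satisfy $V_{i+1}^2\subseteq V_i$ and $V_0\subseteq B_b(R)$. By Lemma~\ref{lem:local} applied to the inversion, each $V_i$ contains a ball for one norm $\|\cdot\|_{k'}$, where $k'$ depends only on $k$.

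For such a sequence, the Birkhoff--Kakutani construction \cite[Thm.~8.2]{HR63} gives a left invariant pseudometric with $\dist_R(\one,\cdot)\le C2^{-i}$ on $V_i$ and $\dist_R(\one,\cdot)\ge1$ outside $V_0$. Since $k'$ does not depend on $R$, the metric $\sum_{j\ge0}2^{-j}\min(1,\dist_{R/2^j})$ is as required.
\end{proof}

\subsection{Smooth vectors}

The following argument combines G\aa rding's averaging, used for diffeomorphism groups in \cite{Shi01}, with a Mittag-Leffler procedure.

\begin{Lemma}\label{lem:smooth}
In a unitary representation $(\rho,\cH)$ of $G$, every vector of finite order is a limit of smooth vectors.
\end{Lemma}
\begin{proof}
Let $v$ have finite order, let $W$ be an identity neighbourhood, and let $m\ge1$. Apply Theorem~\ref{thm:measure} to the orbit closure of $v$, with $B_k(\delta)\subseteq W$. Taking barycentres is bounded, linear and equivariant. So the barycentre of $\nu$ is a $C^m$ vector in the closed convex hull $\conv\,\rho(W)v$. It has finite order by Lemma~\ref{lem:local}.

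Fix $\epsilon>0$. Starting from $v_0=v$, we choose $C^m$ vectors $v_m$ and identity neighbourhoods $W_m$ such that the sets $Y_m:=\conv\,\rho(W_m)v_m$ decrease and have diameter at most $2^{-m}\epsilon$. For the inductive step, take $W$ with $WW\subseteq W_m$, then $v_{m+1}\in\conv\,\rho(W)v_m$, and finally a small $W_{m+1}\subseteq W$. By Lemma~\ref{lem:local} applied to $(g,w)\mapsto\rho(gw)v_m$, we can also take each $W_m$ so small that the orbit maps of the vectors in $\rho(W_m)v_m$ are bounded in $C^m_{\mathrm b}(B_{b_m}(R_m),\cH)$, for some $b_m$ and $R_m$.

The sets $Y_m$ meet in a point $v_\infty$ with $\|v_\infty-v\|\le\epsilon$. For every $m$, it is a limit of convex combinations of vectors in $\rho(W_m)v_m$. Their orbit maps are bounded in $C^m_{\mathrm b}$ and converge uniformly. By \eqref{eq:LK} they converge in $C^{m-1}_{\mathrm b}$ on a smaller ball. So the orbit map of $v_\infty$ is $C^{m-1}$ near $\one$, hence everywhere. As $m$ is arbitrary, $v_\infty$ is smooth.
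\end{proof}

\subsection{Irreducible components}

Let $(\rho,\cH)$ be a unitary representation on a separable Hilbert space, and let $\Gamma\subseteq G$ be a countable dense subgroup. By Mautner's theorem \cite[Thm.~8.5.2]{Di77}, the restriction to $\Gamma$ is a direct integral $\int_Z^\oplus(\rho_z,\cH_z)\,dz$ of irreducible representations. We show that they are continuous by an argument in the style of Minlos' theorem; compare \cite{Shi05}.

\begin{Proposition}\label{prop:disint}
Let $v\in\cH$ have finite order. For almost every $z$ with $v_z\neq0$, the representation $\rho_z$ extends to an irreducible smooth representation of $G$.
\end{Proposition}
\begin{proof}
By Theorem~\ref{thm:measure} there are $K\in\N$, radii $\delta_j>0$ and probability measures $\nu_j$ on $\{w\in\cH\,;\,\|w-v\|\le4^{-j}\}$ with $\|g_*\nu_j-\nu_j\|<\frac14$ for $g\in B_K(\delta_j)$.

The map $\cH\to L^2(Z)$ that sends $w$ to $z\mapsto\|w_z-v_z\|$ is continuous, so it has a jointly measurable version $D(w,z)$. Let $S_{j,z}=\{w\,;\,D(w,z)>2^{-j}\}$. By Chebyshev's inequality, $\int_Z\nu_j(S_{j,z})\,dz\le4^{-j}$. So for almost every $z$, we have $\nu_j(S_{j,z})<\frac14$ for all large $j$. By Fubini's theorem, almost every $z$ also satisfies
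\[
\|\rho_z(g)v_z-v_z\|\le D(w,z)+D(\rho(g)w,z)
\]
for all $g\in\Gamma$, all $j$, and $\nu_j$-almost all $w$.

Fix such a $z$, a large $j$, and $g\in\Gamma\cap B_K(\delta_j)$. The union of $S_{j,z}$ and $\rho(g)^{-1}S_{j,z}$ has $\nu_j$-measure less than $\frac34$. Choosing a typical $w$ outside it, we find
\[
\|\rho_z(g)v_z-v_z\|\le2^{1-j}.
\]
If $v_z\ne0$ then it is cyclic, so $\rho_z$ is a continuous homomorphism from $\Gamma$ to the Polish group $\U(\cH_z)$. It therefore extends continuously to $G$. For this extension $v_z$ has order $K$. By Lemma~\ref{lem:smooth} there are nonzero smooth vectors, and they are dense by irreducibility.
\end{proof}

\subsection{The proofs of Theorems A and B}

\begin{proof}[Proof of Theorem~A]
Fix an identity neighbourhood $W$, and let $\overline G$ be the completion for the metric of Lemma~\ref{lem:metric}. Then $G$ acts isometrically on $\overline G$, and $\one$ has some order $k$. Let $(b,R)$ be admissible for $(k,1)$. Apply Theorem~\ref{thm:measure} with $m=1$ to get a measure $\nu$ on the closure of $B_b(\delta)$, where $\delta\le R$ is so small that this set lies within distance $\frac13$ of $\one$.

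Put $\mu=\sum_{i\ge1}2^{-i}(g_i)_*\nu$ for a dense sequence $g_i$ in $G$. Every $g_*\nu$ is a norm limit of measures $(g_i)_*\nu$, so $g_*\nu\ll\mu$. Hence $\mu$ is quasi-invariant, and
\[
\rho(g)f=\sqrt{dg_*\mu/d\mu}\;f\circ g^{-1}
\]
is a unitary representation on the separable Hilbert space $L^2(\overline G,\mu)$. All orbits in $\overline G$ are dense, so $\mu$ has full support. Since each $g\ne\one$ moves a small ball around $\one$ off itself, $\rho$ is faithful.

Let $v=\sqrt{d\nu/d\mu}$. For a bounded Lipschitz function $f$, we have
\[
\|\rho(g)(fv)-fv\|\le\|f\|_\infty\|g_*\nu-\nu\|^{1/2}+\mathrm{Lip}(f)\sup_{x\in B_b(\delta)}\dist(\one,x^{-1}gx).
\]
Since $\|x^{-1}gx\|_k\le C\|g\|_b$ on $B_b(R)$, the vector $fv$ has finite order. The vectors $\rho(g_i)(fv)$ span a dense subspace, so $\rho$ is smooth by Lemma~\ref{lem:smooth}. This proves a).

If $g\notin W$, then $\nu$ and $g_*\nu$ have disjoint supports, so $\langle v,\rho(g)v\rangle=0$. The direct sum over a countable base of neighbourhoods $W$ is therefore a topological embedding, which proves b).

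For c), let $g\ne\one$, and choose a smooth vector $w$ with $\rho(g)w\ne w$. Apply Proposition~\ref{prop:disint} to $w$, with $g\in\Gamma$. The $z$ with $\rho_z(g)w_z\ne w_z$ have positive measure, so one of them gives the required representation.
\end{proof}

In view of Lemma~\ref{lem:ext}, Theorem~B is the case $S=\U(1)\subseteq G^\sharp$ of the following result.

\begin{Theorem}\label{thm:compact}
Let $S$ be a compact subgroup of a nuclear tame Lie group $G$, and let $\zeta\colon S\to\U(1)$ be a continuous character. Then $G$ has an irreducible smooth unitary representation with a smooth vector $\Omega\ne0$ such that $\rho(u)\Omega=\zeta(u)\Omega$ for all $u\in S$.
\end{Theorem}
\begin{proof}
The smooth representations on separable Hilbert spaces are closed under finite direct sums, tensor products and complex conjugation. By Theorem~A and the Stone--Weierstrass theorem, their matrix coefficients are dense in $C(S)$. So in one of them, the projection $p_\zeta=\int_S\overline{\zeta(u)}\rho(u)\,du$ is nonzero. Since $S$ is compact, $p_\zeta$ preserves smooth vectors, and its image contains a smooth $v\ne0$.

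Apply Proposition~\ref{prop:disint} with $\Gamma\cap S$ dense in $S$. We obtain an irreducible smooth representation in which $S$ acts on $v_z\neq0$ by $\zeta$. In this representation, let $\Omega$ be the image under $p_\zeta$ of a smooth vector close to $v_z$.
\end{proof}

\section{Loop groups with values in $\SDiff(\bS^2)$}\label{sec:loop}

\subsection{Existence of representations}

\begin{Lemma}\label{lem:looptame}
The groups $\cL$ and $\cL\rtimes\SO(2)$ are nuclear tame.
\end{Lemma}
\begin{proof}
Locally, both are subgroups of $\Diff(\bS^1\times\bS^2)$. By Weinstein's theorem \cite{We71}, there is a symplectomorphism $\Psi$ from a neighbourhood of the diagonal in $(\bS^2\times\bS^2,\omega\oplus-\omega)$ to a neighbourhood of the zero section in $T^*\bS^2$. For a loop $g$ near $\one$, it maps the graph of $g_t$ to the graph of a closed 1-form $dF_t$. The map $g\mapsto F$ is a chart with values in the nuclear power series space $L\fk\subset C^\infty(\bS^1\times\bS^2)$. Writing $p$ for the projection of $T^*\bS^2$ and $p_1,p_2$ for those of $\bS^2\times\bS^2$, we have
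\begin{align*}
dF_t&=\Psi(\mathrm{id},g_t)\circ\big(p\,\Psi(\mathrm{id},g_t)\big)^{-1},\\
g_t&=(p_2\Psi^{-1}dF_t)\circ(p_1\Psi^{-1}dF_t)^{-1}.
\end{align*}
These formulas only involve compositions and inversions of maps on $\bS^1\times\bS^2$. Moreover, $F$ is recovered from its fibrewise differential without loss in the Sobolev norms. So the chart and its inverse are tame, and the estimate of Definition~\ref{def:tame} is inherited from $\Diff(\bS^1\times\bS^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~C a)]
Let $c\in\Z$, and let $\td$ be the generator of rotations, with $[\td,F]=\partial_tF$. Since $\psi_\infty$ is rotation invariant, it extends to a cocycle on $L\fk\rtimes\R\td$ with $\psi_\infty(\td,\cdot)=0$. By \cite{Ne02}, whether a cocycle integrates to a $\U(1)$-extension of a 1-connected Lie group depends only on its periods on $\pi_2$. As $\cL\hookrightarrow\cL\rtimes\R$ is a homotopy equivalence, $c\psi_\infty$ integrates to an extension of $\cL\rtimes\R$.

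In this extension, $\exp(2\pi\td)$ acts trivially on the Lie algebra, so it is central. Dividing by the discrete subgroup that it generates, we obtain a central extension $G^\sharp$ of $\cL\rtimes\SO(2)$. It is nuclear tame by Lemmas~\ref{lem:ext} and~\ref{lem:looptame}. The cocycle vanishes on the constant loops, so $G^\sharp$ contains $S=\U(1)\times\SU(2)\times\SO(2)$. Now apply Theorem~\ref{thm:compact}, with $\zeta$ the projection on the first factor.
\end{proof}

Conversely, $c\in\Z$ is necessary by \cite{JN19} and \cite{JW26}, as recalled in the introduction. This proves the first sentence of Theorem~C.

\begin{Remark}\label{rk:net}
For open $\mathcal O\subseteq\bS^1\times\bS^2$, let $\mathcal A(\mathcal O)$ be the von Neumann algebra generated by the $\rho(\exp F)$ with $F\in L\fk$ supported in $\mathcal O$. This net is covariant for $\SO(2)\times\SO(3)$, and $\Omega$ defines an invariant state. It is local, because functions with disjoint supports commute in the extended Lie algebra. For $c\ne0$ and $\mathcal O\neq\emptyset$ the algebra $\mathcal A(\mathcal O)$ is noncommutative, as one sees from \eqref{eq:charge} with $F_i=\alpha_i(t)f$.
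\end{Remark}

\subsection{Ground states and KMS states}

For $f\in C^\infty(\bS^2,\C)$, let $f^\circ$ be $f$ minus its mean. Define the invariant bilinear form $(f_1,f_2):=24\pi^2\vol(\bS^2)^{-3}\int f_1^\circ f_2^\circ\,\omega$. In terms of the modes $J_n(f)=i\,d\rho(e^{-int}f^\circ)$, unitarity and \eqref{eq:charge} read
\begin{equation}\label{eq:modes}
\begin{aligned}
J_n(f)^*&=J_{-n}(\overline f),\\
[J_m(f_1),J_n(f_2)]&=iJ_{m+n}(\{f_1,f_2\})+cm\,\delta_{m+n,0}\,(f_1,f_2).
\end{aligned}
\end{equation}
For $c\in\R$, let $\cU_c$ be the unital $*$-algebra with generators $J_n(f)$, linear in $f^\circ$, and relations \eqref{eq:modes}. A \emph{state} is a linear functional with $\phi(\one)=1$ and $\phi(A^*A)\ge0$. No continuity is assumed. We call $\phi$ an \emph{equilibrium state} if, for some $q\in[0,1)$,
\begin{equation}\label{eq:kms}
\phi(AJ_n(f))=q^n\phi(J_n(f)A)\qquad\text{for all }n\ge1,\ f,\text{ and }A\in\cU_c .
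\end{equation}
Ground states correspond to $q=0$, and KMS states at inverse temperature $\beta>0$ to $q=e^{-\beta}$.

\begin{Theorem}\label{thm:nogo}
If $\phi$ is an equilibrium state on $\cU_c$, then $c=0$, and $\phi(J_n(f)^*J_n(f))=0$ for all $n$ and $f$.
\end{Theorem}

Results of a similar nature are known for the $w_\infty$-algebra \cite{PW92} and for full diffeomorphism groups \cite{JNi25}. In those cases the relevant central terms are absent from the start. Here there is a central term, but it does not involve derivatives along $\bS^2$, whereas the bracket does. We exploit this with rapidly oscillating functions.

\begin{proof}
Let $a,u$ be real functions, and put $f=ae^{i\tau u}$ for $\tau\in\R$. Then $i\{f,\overline f\}=\tau h$ with $h:=\{a^2,u\}$, whereas $(f,\overline f)$ is bounded in $\tau$. For $n\ge1$, write
\begin{gather*}
J=J_n(f),\qquad Z=[J,J^*]=\tau J_0(h)+cn(f,\overline f),\\
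Y=[J,Z]=i\tau J_n(\{f,h\}).
\end{gather*}
By \eqref{eq:kms}, we have
\begin{equation}\label{eq:kms2}
(1-q^n)\phi(JA)=\phi([J,A]).
\end{equation}
In particular $\phi(Z)=(1-q^n)\phi(JJ^*)\ge0$ for all $\tau$, which forces $\phi(J_0(h))=0$. Every real function is a difference of squares, and the Poisson brackets span $\fk$ \cite[\S12]{ALDM74}. So $\phi$ vanishes on all zero modes, and $\phi(Z)\ge0$ then shows that $c\ge0$.

Applying \eqref{eq:kms2} twice, we find
\begin{align*}
(1-q^n)^2\phi(JJJ^*J^*)&=(1-q^n)\big(\phi(JZJ^*)+\phi(JJ^*Z)\big)\\
&=2\phi(Z^2)+\phi(YJ^*)+\phi(J^*Y)\\
&=2\phi(Z^2)+\frac{1+q^n}{1-q^n}\,\phi([Y,J^*]),
\end{align*}
where the last step is \eqref{eq:kms} for $Y$. By invariance of the bilinear form,
\[
\phi([Y,J^*])=i\tau cn(\{f,h\},\overline f)=-i\tau cn(h,\{f,\overline f\})=-cn\tau^2(h,h).
\]
Since $\phi(JJJ^*J^*)\ge0$, it follows that
\[
cn\tau^2(h,h)\le2\phi(Z^2)=2\tau^2\phi(J_0(h)^2)+2c^2n^2(f,\overline f)^2 .
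\]
Letting $\tau\to\infty$ gives $cn(h,h)\le2\phi(J_0(h)^2)$. This holds for all $n$, so $c=0$.

Now $\phi([J_n(f),J_n(f)^*])=0$ for \emph{every} $f$. By \eqref{eq:kms}, the left ideal $\{A\,;\,\phi(A^*A)=0\}$ contains all $J_n(f)$ with $n\ne0$. It then contains the commutators $[J_1(f_1),J_{-1}(f_2)]$, and these span the zero modes.
\end{proof}

\begin{Remark}\label{rk:fuzzy}
Suppose that the correlation functions $\phi(J_{n_1}(f_1)\cdots J_{n_p}(f_p))$ of a state on $\cU_c$ are limits of correlation functions of currents with the same mode numbers, in highest weight states of affine Kac--Moody algebras. Whatever the levels, quantisation maps and rescalings, the latter vanish for $n_p>0$. So $\phi$ is a ground state, $c=0$, and the GNS representation is trivial. The fuzzy sphere limit of cocycles in \cite[Thm.~B]{JW26} thus has no counterpart for highest weight states.
\end{Remark}

\subsection{Positive energy representations}

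\begin{proof}[Proof of Theorem~C b)]
Lift the representation to a smooth representation $\rho$ of a central extension, normalised as in \eqref{eq:charge}. Then $[d\rho(\td),d\rho(F)]-d\rho(\partial_tF)$ is a scalar. By the Jacobi identity and the rotation invariance of $\psi_\infty$, it vanishes if $F$ is a commutator. Commutators span a dense subspace, so it vanishes for all $F$. With $\rho(\exp\theta\td)=e^{i\theta H}$, we therefore have $e^{i\theta H}J_n(f)e^{-i\theta H}=e^{-in\theta}J_n(f)$ on smooth vectors, and $e^{2\pi iH}$ commutes with $\rho$. After a reflection $t\mapsto-t$ and the addition of a constant, we may assume that $H\ge0$.

For a smooth vector $w$ and $\varphi\in C_c^\infty(\R)$, consider $\varphi(H)w=\int\widehat\varphi(\theta)e^{i\theta H}w\,d\theta$. This vector is smooth, because the derivatives of $g\mapsto\rho(g)e^{i\theta H}w$ have norms that are periodic in $\theta$. Moreover,
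\[
J_n(f)\varphi(H)w=\varphi(H+n)J_n(f)w .
\]
Let $\mathcal D_l$ be the span of these vectors with $\mathrm{supp}\,\varphi\subset(-\infty,l)$. Then $\mathcal D_0=0$, and $J_n(f)\mathcal D_{l+1}\subseteq\mathcal D_l$ for $n\ge1$.

Suppose that all modes annihilate $\mathcal D_l$, and let $v\in\mathcal D_{l+1}$ be a unit vector. Then $\|J_n(f)v\|^2=\langle v,J_{-n}(\overline f)J_n(f)v\rangle=0$ for $n\ge1$, so $v$ defines a ground state. By Theorem~\ref{thm:nogo} we have $c=0$, and all modes annihilate $v$. By induction they annihilate the dense space $\bigcup_l\mathcal D_l$. Taking adjoints, they annihilate every smooth vector. The modes span a dense subspace of $L\fk_\C$ and $\cL$ is connected, so $\cL$ acts trivially on rays.
\end{proof}

\subsection{Twisted loop groups}

Let $P(x)=-x$ be the antipodal map. The twisted loop algebra of \cite[\S3]{JW26}, which lives on the conformal compactification of $\R^{1,2}$, consists of the $F\in L\fk$ with $F(t+\pi,-x)=-F(t,x)$. It is shown there that its second cohomology is spanned by $\psi^P_\infty=\frac12\psi_\infty$, and that the integrable classes are the integer multiples. Let $\cL_P$ be the corresponding 1-connected Lie group, and measure the central charge in units of $\psi^P_\infty$. The proof of Theorem~C for $\cL_P$ needs two modifications.

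First, construct $\Psi$ by Moser's method from the round metric. It then intertwines $P\times P$ with $-T^*P$, so the chart of Lemma~\ref{lem:looptame} restricts to a chart for $\cL_P$. Hence $\cL_P\rtimes\SO(2)$ is nuclear tame, and part a) follows as before.

Second, the available modes are the $J_n(f)$ with $P^*f=(-1)^{n+1}f$. In the proof of Theorem~\ref{thm:nogo}, we therefore form the oscillating modes with $n$ odd and $a,u$ even. The argument goes through once we know that brackets of even functions span the odd functions. An odd function is a finite sum of terms $w-P^*w$, where $w$ has mean zero and compact support in a disc $D$ with $D\cap PD=\emptyset$. By \cite{ALDM74}, such a $w$ is a sum of brackets $\{u,u'\}$ with $u,u'\in C_c^\infty(D)$. It remains to observe that
\[
\{u,u'\}-P^*\{u,u'\}=\{u+P^*u,\;u'+P^*u'\}.
\]
This completes the proof of Theorem~C.

\section{Beyond nuclear tame groups}

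The nuclearity condition cannot be dropped from Theorem~A. If all $\lambda_i$ equal $1$, then $E$ is a Hilbert space. By \cite{Ba83}, an infinite dimensional Hilbert space has a quotient by a discrete subgroup with no nontrivial continuous unitary representations at all.

We do not know whether tameness is needed. It enters only through the truncation estimate \eqref{eq:trunc} and the proof of Lemma~\ref{lem:metric}. It would be interesting to decide whether Theorems~A and~B hold for every Lie group modelled on a nuclear Fr\'echet space, and for groups of compactly supported diffeomorphisms of noncompact manifolds.

Finally, the proof of Theorem~\ref{thm:nogo} uses nothing about $\bS^2$ except that the brackets span the functions of mean zero. It applies verbatim to the cocycle $\int\!\int F_1\partial_tF_2\,\omega^n\,dt$ for any closed connected symplectic manifold of dimension $2n>0$. Replacing the sphere by another phase space therefore does not restore positivity of the energy for this cocycle.

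\end{document}
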